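\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\e}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\uloc}{\mathrm{uloc}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{Global existence, eventual regularity and energy decay for Navier-Stokes flows with non-decaying random data}
\author{Claude}
\date{Autonomous unpublished manuscript}
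\maketitle

\begin{abstract}
We study the three dimensional Navier-Stokes equations with random data which do not decay at spatial infinity and are small only in the sense of moments. Such data may contain a positive density of arbitrarily large and rough eddies. We prove that almost surely there is a global local energy solution whose energy per unit volume is $O(1/t)$, and which near every point is eventually regular and of size $O(t^{-1/2})$. This covers randomizations of small fields in $L^2_\uloc$ and of arbitrary fields in the Wiener amalgam spaces $E^2_q$, $q<\infty$. It also gives spatially homogeneous statistical solutions with decaying energy, for Gaussian data of small variance and for dilute gases of vortices of any strength. The results follow from a deterministic criterion. Its proof uses a new monotone quantity, in which the cut-off function of the local energy estimate is selected by the solution.
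\end{abstract}

\tableofcontents

\section{Introduction}

We are interested in the long time behavior of the Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tu-\Delta u+u\cdot\nabla u+\nabla\pi=0,\qquad \dv u=0\qquad\text{in }\R^3\times(0,\infty),
\end{equation}
when the initial velocity $u_0$ has no decay at spatial infinity.

Decay is conveniently measured in the Wiener amalgam spaces $E^p_q$. Their norm is the $\ell^q(\Z^3)$ norm of the numbers $\|u_0\|_{L^p(Q_k)}$, where $Q_k=k+[0,1)^3$. Thus $E^p_p=L^p$ and $E^p_\infty=L^p_\uloc$. The closure of the test functions in $L^2_\uloc$ is denoted by $E^2$. The results closest to ours are the following.
\begin{enumerate}
\item Kato \cite{Kato} obtains global decaying solutions for small data in $L^3$. Bradshaw, Lai and Tsai \cite{BLT} obtain global solutions for small data in $E^3_q$ with $q\le3$. For $q>3$, and in particular for the class $L^3_\uloc$ of Maekawa and Terasawa \cite{MT}, their solutions are local in time. Koch and Tataru \cite{KT} need no decay, but their $BMO^{-1}$ condition asks for smallness at every location and every scale.

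\item Leray's global weak solutions \cite{Leray} have been extended to data in $E^2$ \cite{LR,KS}, to data whose oscillation decays \cite{KwT}, to weighted spaces \cite{FL}, and to data with $\int_{B_R}|u_0|^2=o(R^2)$ \cite{BKT}. See \cite{BT20,BT21,BCT} for intermediate classes, and \cite{CH} for a recent construction of global smooth solutions with infinite energy.

\item Eventual regularity of local energy solutions holds for data in $E^2_q$ with $q\le3$ \cite{BT20,BT21,BLT}. It holds above a paraboloid if $\int_{B_R}|u_0|^2=o(R)$ \cite{BKT,BCT}.

\item For translation invariant random data of finite mean energy, Vishik and Fursikov \cite{VF} construct global statistical solutions. Basson \cite{Bas} shows that they can be taken suitable. Their mean energy is bounded. Whether it decays is a basic question in the theory of homogeneous turbulence \cite{Bat,Saf}. We know of no rigorous answer outside periodic or uniformly small settings.
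\end{enumerate}

The theme of \cite{BLT} is that spatial decay of the data produces regularity at large times, with threshold $q=3$. We show that statistical independence can replace spatial decay altogether. For random data the long time theory extends to $q=\infty$.

We use the following class of solutions, as in \cite{BKT}. Let $\Gamma(x)=(4\pi|x|)^{-1}$. A \emph{global local energy solution} is a distributional solution of \eqref{NS} with these properties:
\begin{itemize}
\item $u\in L^\infty(0,T;L^2(B_R))\cap L^2(0,T;H^1(B_R))$ and $\pi\in L^{3/2}(B_R\times(0,T))$ for all $R,T<\infty$;
\item $u$ is weakly continuous in time with values in $L^2_\loc$, and $u(t)\to u_0$ in $L^2_\loc$ as $t\to0^+$;
\item $\partial_t|u|^2+2|\nabla u|^2\le\Delta|u|^2-\dv\big((|u|^2+2\pi)u\big)$ in the sense of distributions;
\item in each ball $B$ with center $x_B$, up to a function of time,
\[
\pi=(-\Delta)^{-1}\dv\dv(1_{2B}\,u\otimes u)+\int_{\R^3\setminus2B}\big(\nabla^2\Gamma(x-y)-\nabla^2\Gamma(x_B-y)\big):u\otimes u(y)\,dy.
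\]
\end{itemize}
We say that such a solution \emph{relaxes} with constant $C$ if
\begin{equation}\label{relax}
\limsup_{R\to\infty}\frac1{R^3}\int_{B_R}|u(t)|^2\le\frac C{1+t}\quad\text{for all }t\ge0,\qquad
\limsup_{R\to\infty}\frac1{R^3}\int_0^{R^2}\!\!\int_{B_R}|u|^2\le C,
\end{equation}
and if for every $x\in\R^3$ there is $T(x)<\infty$ such that
\begin{equation}\label{eventual}
|u|\le Ct^{-1/2}\quad\text{a.e. in }B_{\sqrt t/2}(x)\times(\tfrac78t,\tfrac98t),\qquad\text{for all }t\ge T(x).
\end{equation}

\subsection{Random data}

We write $\PP$ for the Helmholtz projection, and $\Prob$ and $\Ex$ for probability and expectation. All our data have the form $u_0=\curl\psi$.

\begin{theorem}[Almost sure relaxation]\label{th.random}
There is $\delta_0>0$, and for $p>3$ and $L\ge1$ there is $\delta(p,L)>0$, with the following property. Let $\psi$ be a random field of one of two types.
\begin{itemize}
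\item[(I)] $\psi=\sum_{k\in\Z^3}\curl(-\Delta)^{-1}F_k$, so that $u_0=\sum_k\PP F_k$. The $F_k$ are independent random vector fields in $L^2$, supported in $B_2(k)$, and for all but finitely many $k$,
\[
\Ex F_k=0,\qquad \Ex\|F_k\|_{L^2}^{100}\le\delta_0 .
\]
\item[(II)] $\psi\in H^1_\loc$, its restrictions to any two sets at distance at least $L$ are independent, and
\[
\sup_k\Ex\|\psi\|_{H^1(Q_k)}^{2p}\le\delta(p,L).
\]
\end{itemize}
Then almost surely \eqref{NS} has a global local energy solution with data $u_0=\curl\psi$ which relaxes. The constant $C$ is absolute in case {\rm(I)} and depends only on $p$ in case {\rm(II)}.
\end{theorem}

\emph{Comments on Theorem \ref{th.random}:}
\begin{enumerate}
\item Let $f\in L^2_\uloc$ and $F_k=g_k1_{Q_k}f$, where the $g_k$ are independent random signs or standard Gaussians. Then (I) holds whenever $\limsup_{|k|\to\infty}\|f\|_{L^2(Q_k)}$ is small. This includes every small $f$ in $L^2_\uloc$ or $L^3_\uloc$, and every $f\in E^2_q$ with $q<\infty$, of any size. By scaling it also includes every bounded $f$, if the cubes are taken small enough. Randomization is used in \cite{NPS} to treat rough data on the torus. Here it acts at large scales.

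\item Let $\xi$ be a vector valued white noise and $\rho\in C_c^\infty(B_{1/4})$. For small $\sigma$, the Gaussian field $u_0=\sigma\PP(\rho*\xi)$ is of type (I), with $F_k=\sigma\rho*(1_{Q_k}\xi)$. The field $u_0=\sigma\curl(\rho*\xi)$ is of type (II). When $\int\rho\ne0$, these have the large scale spectra associated with Saffman and Batchelor, respectively.

\item Another field of type (II) is $\psi=\sum_j\psi_j(\cdot-x_j)$. Here $(x_j)$ is a Poisson process of small intensity, and the $\psi_j\in H^1_0(B_1)$ are i.i.d.\ and independent of it, with $\Ex\|\psi_j\|_{H^1}^{8}<\infty$. The individual vortices may have any Reynolds number and any profile.

\item The Gaussian fields above almost surely belong neither to $L^2_\uloc$ nor to $BMO^{-1}$, and $\int_{B_R}|u_0|^2$ grows like $R^3$. Subtracting a field which is small in $BMO^{-1}$ leaves a remainder with the same growth. Hence Calder\'on's splitting \cite{Cal} does not reduce the problem to the results listed above. We make no assumption on the regularity or uniqueness of the flow inside the large eddies.
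\end{enumerate}

Theorem \ref{th.random} does not require translation invariance. When the data has this property, the solution can be chosen to share it.

\begin{theorem}[Decay of homogeneous turbulence]\label{th.hom}
Let $\psi$ be as in Theorem \ref{th.random}, and assume that its law is invariant under the translations of $\R^3$. Then there is a random global local energy solution $u$, with translation invariant law, such that $u(0)$ has the law of $\curl\psi$. It relaxes almost surely, and
\begin{equation}\label{meandecay}
\Ex\int_{Q_0}|u(t)|^2\,dx\le\frac C{1+t},\qquad\int_0^\infty\Ex\int_{Q_0}|u(t)|^2\,dx\,dt\le C .
\end{equation}
\end{theorem}

\emph{Comments on Theorem \ref{th.hom}:}
\begin{enumerate}
\item The theorem applies to the Gaussian and Poisson fields above.

\item Three questions are left open. We do not treat data with large moments, and in particular not arbitrary deterministic data in $L^2_\uloc$. We do not reach the rates $t^{-3/2}$ and $t^{-5/2}$ which the heat equation predicts for the two Gaussian examples. Finally, our estimates concern limits of Leray's approximation, and not every local energy solution.
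\end{enumerate}

\subsection{A deterministic criterion}

Fix $\beta\in(0,1)$ and set $\gamma=(1-\beta)/4$. A \emph{chain} is a finite sequence $Y=(y_1,\dots,y_n)$, $n\ge0$, of distinct points of $\R^3$. Its \emph{cost} at scale $r$, seen from $x$, is
\[
\ell_r(x,Y)=\sum_{i=1}^n\big(r^\beta+|y_i-y_{i-1}|^\beta\big),\qquad y_0=x .
\]
We write $\ell=\ell_1$. For $\kappa>0$ and nonnegative numbers $X=(X_k)_{k\in\Z^3}$, let
\begin{equation}\label{Ndef}
N_\kappa(X;x)=\sup\Big\{\sum_{k\in Y}X_k-\kappa\,\ell(x,Y):\ Y\text{ is a chain in }\Z^3\Big\}\in[0,\infty].
\end{equation}
Since $|y-y'|^\beta$ is a metric, $N_\kappa(X;x)\le N_\kappa(X;x')+\kappa|x-x'|^\beta$.

\begin{theorem}[Deterministic criterion]\label{th.det}
For each $\beta\in(0,1)$ there are $\kappa,C>0$ such that the following holds. Let $\psi\in H^1_\loc$, and put
\[
e_k=\|\psi\|_{H^1(Q_k)}^2,\qquad N(x)=N_\kappa(e;x).
\]
If $N(0)<\infty$, then \eqref{NS} has a global local energy solution with data $\curl\psi$ such that, for all $x\in\R^3$,
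\begin{align}
\int_{B_R(x)}|u(t)|^2&\le\frac{CR^3}{1+t}+C(1+t)^\gamma N(x),&&t\ge0,\ R\ge\sqrt{1+t},\label{det1}\\
\int_0^{R^2}\!\!\int_{B_R(x)}|u|^2&\le CR^3+CR^{2+2\gamma}N(x),&&R\ge1,\label{det2}
\end{align}
and \eqref{eventual} holds with $T(x)=C(1+N(x))^{4/(1+\beta)}$. In particular, $u$ relaxes.
\end{theorem}

\emph{Comments on Theorem \ref{th.det}:}
\begin{enumerate}
\item We always have $N(x)\le\sum_k(e_k-\kappa)_+$, so every divergence free $u_0\in L^2$ is admitted. As $\beta\to1$, the exponent in $T(x)$ tends to the exponent $2$ in Leray's eventual regularity theorem.

\item Let $\psi$ be supported in unit balls whose centers are at least $L$ apart, with squared $H^1$ norm at most $A$ on each ball. If $L\ge6+(A/\kappa)^{1/\beta}$, then $N\le A$ everywhere. The balls need no periodic arrangement.

\item The power $1/t$ is optimal in this class. For small $c$, the potential $\psi=c\,(0,0,\sum_{j\ge1}j^{-2}\sin(2^{-j}x_2))$ has $N\equiv0$. It generates a shear flow whose energy per unit volume is at least $c't^{-1}(\log t)^{-4}$ for large $t$.
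\end{enumerate}

The proof meets two difficulties. The first is that a large eddy can throw energy far away, and can collect the energy of the smaller eddies on its way. The energy flux is cubic, and a cut-off function fixed in advance does not control this process. We let the solution choose the cut-off, by maximizing the energy near a chain minus the cost of that chain. For a maximizing chain, the energy is small wherever the cut-off is not close to one, since otherwise it would pay to add a point. The flux then becomes a lower order term.

The second difficulty is that energy may escape dissipation by moving to large scales. We write the rough part of the solution as $\PP\dv\Sigma$, where $\Sigma$ records the accumulated stress. A bounded feedback term drains $\Sigma$ into a small Koch-Tataru solution.

Several ingredients are borrowed. The decomposition into a small mild part and a part controlled by energy is Calder\'on's \cite{Cal}. Playing dissipation against low frequencies goes back to Schonbek \cite{Sch}. The feedback term resembles nudging \cite{AOT}, and the function $h$ below follows a device of Boccardo and Gallou\"et \cite{BG}. The quantity \eqref{Ndef} is a variant of the greedy lattice animals of \cite{CGGK}.

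\medskip\noindent\textbf{Organization:} Section \ref{sec2} collects estimates for Leray's regularized flows. Section \ref{sec3} introduces the monotone quantity and proves Theorem \ref{th.det}. Section \ref{sec4} proves Theorems \ref{th.random} and \ref{th.hom}.

\section{Estimates for regularized flows}\label{sec2}

In Sections \ref{sec2} and \ref{sec3}, the constants $C$ and $c$ depend only on $\beta$ unless indicated. In particular, they do not depend on the parameters $M$ and $\e$ introduced below. We write $\jb x=(1+|x|^2)^{1/2}$ for vectors and for matrices, using the Frobenius norm. We set $(\dv F)_j=\partial_iF_{ij}$. The cube $Q_k^*$ is concentric with $Q_k$ and has side $7$.

Let $J=J_\lambda$ be convolution with a standard nonnegative mollifier supported in $B_\lambda$, where $0<\lambda\le1$. For $\psi\in C_c^\infty$, Leray's system
\begin{equation}\label{reg}
\partial_tu-\Delta u+\dv(Ju\otimes u)+\nabla\pi=0,\qquad\dv u=0,\qquad u(0)=\curl\psi,
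\end{equation}
has a unique solution which belongs to $C^1([0,\infty);H^s)$ for every $s$. We call it a \emph{regularized flow}. It satisfies
\begin{equation}\label{LEE}
\partial_t|u|^2+2|\nabla u|^2=\Delta|u|^2-\dv\big(|u|^2Ju+2\pi u\big).
\end{equation}

Write $\Gamma=\Gamma_0+\Gamma_1$, where $\Gamma_0$ is supported in $B_1$ and $\Gamma_1$ is smooth. Let $\Pi_jF=\partial_i\partial_l\Gamma_j*F_{il}$ for $j=0,1$, so that $\pi=(\Pi_0+\Pi_1)(Ju\otimes u)$. The operator $\Pi_0$ is bounded on $L^r$ for $1<r<\infty$, and it enlarges supports by at most one. The kernel $K=\nabla^2\Gamma_1$ of $\Pi_1$ satisfies
\begin{equation}\label{K}
|K(x)|\le C\jb x^{-3},\qquad|\nabla K(x)|\le C\jb x^{-4}.
\end{equation}

\subsection{Dissipation and pressure}

\begin{lemma}\label{lem.diss}
Let $u$ be a regularized flow and $I\subset[0,\infty)$ an interval of length one. Assume that
\[
\int_{Q_k}|u(t)|^2\le A\jb k^\beta\qquad\text{for all }k\in\Z^3,\ t\in I.
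\]
Let $\tilde\pi=\pi-\Pi_1(Ju\otimes u)(0,t)$. Then for every $R\ge1$,
\[
\|\nabla u\|_{L^2(B_R\times I)}^2+\|u\|_{L^{10/3}(B_R\times I)}^2+\|\tilde\pi\|_{L^{5/3}(B_R\times I)}\le C_R(A+A^3).
\]
\end{lemma}

\begin{proof}
Put $A_k=A\jb k^\beta$. Let $d_k$ and $d_k^*$ be the integrals of $|\nabla u|^2$ over $Q_k\times I$ and $Q_k^*\times I$. By \eqref{K} and $\beta<1$,
\begin{equation}\label{farp}
\|\nabla\Pi_1(Ju\otimes u)\|_{L^\infty(Q_k^*)}\le CA\sum_l\jb{k-l}^{-4}\jb l^\beta\le CA_k .
\end{equation}
The Gagliardo-Nirenberg inequality gives $\int_I\int_{Q_k^*}|u|^3\le CA_k^{3/4}(A_k+d_k^*)^{3/4}$.

Test \eqref{LEE} with a cut-off which equals one on $Q_k$ and vanishes at distance one from it. Subtract from $\Pi_1(Ju\otimes u)$ its value at $k$. For any $\eta>0$ we get
\[
d_k\le CA_k+CA_k^{3/2}+CA_k^{3/4}(A_k+d_k^*)^{3/4}\le\eta d_k^*+C_\eta(A+A^3)\jb k^3 .
\]
Multiply by $\jb k^{-7}$ and sum over $k$. The sums are finite because $u$ has finite energy, so a small $\eta$ gives $\sum_k\jb k^{-7}d_k\le C(A+A^3)$. The bound in $L^{10/3}$ follows by interpolation. The bound on $\tilde\pi$ follows from it and from \eqref{farp}.
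\end{proof}

\subsection{Splitting with feedback}

Let $M\ge1$ be large and $\e\in(0,1)$ small. They will be fixed in Section \ref{sec3}. Set
\[
\tau=1+t,\qquad\theta=\e\tau^{-\gamma}.
\]
Given a regularized flow $u$, we look for a vector field $a$ and a matrix field $\Sigma$ such that
\begin{align}
\partial_ta-\Delta a&=\PP\dv(G-Ja\otimes a),&a(0)&=0,\label{a.eq}\\
\partial_t\Sigma-\Delta\Sigma&=-\cT,&\Sigma_{ij}(0)&=\epsilon_{jil}\psi_l,\label{S.eq}
\end{align}
where $\epsilon_{jil}$ is the Levi-Civita symbol and
\begin{equation}\label{ZGT}
Z=\frac{M}{\sqrt\theta}\,\Sigma,\qquad G=\frac{\sqrt\theta}\tau\,\frac Z{\jb Z},\qquad\cT=Ju\otimes u-Ja\otimes a+G .
\end{equation}
Note that $\dv\Sigma(0)=\curl\psi$.

We use the linear estimate of Koch and Tataru \cite{KT}. Define
\[
\|F\|_{\mathcal Y}=\sup_{t>0}t\|F(t)\|_{L^\infty}+\sup_{x,R}\frac1{R^3}\int_0^{R^2}\!\!\int_{B_R(x)}|F|,\qquad\|v\|_{\mathcal X}=\big\||v|^2\big\|_{\mathcal Y}^{1/2}.
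\]
Their estimate is
\begin{equation}\label{KTest}
\Big\|\int_0^te^{(t-s)\Delta}\PP\dv F(s)\,ds\Big\|_{\mathcal X}\le C\|F\|_{\mathcal Y}.
\end{equation}

\begin{lemma}\label{lem.split}
If $\e$ is small, depending only on $\beta$, then \eqref{a.eq}--\eqref{ZGT} has a solution in $C^1([0,\infty);H^s)$ for every $s$. It satisfies
\begin{equation}\label{a.est}
\|a(t)\|_{L^\infty}\le C\sqrt{\e/\tau},\qquad\int_0^{R^2}\!\!\int_{B_R(x)}|a|^2\le C\e R^3 .
\end{equation}
Moreover, $w=u-a$ satisfies
\begin{equation}\label{w.eq}
w=\PP\dv\Sigma,\qquad\partial_tw-\Delta w+\dv\cT+\nabla(\Pi_0+\Pi_1)\cT=0 .
\end{equation}
\end{lemma}

\begin{proof}
The feedback $G$ is a smooth function of $\Sigma$ and $t$ which vanishes at $\Sigma=0$. So the system is semilinear. It has a local solution in every $H^s$, which continues as long as $a$ and $\Sigma$ stay bounded.

Whatever $\Sigma$ is, we have $|G|\le\sqrt\e\,\tau^{-1-\gamma/2}$, and hence $\|G\|_{\mathcal Y}\le C\sqrt\e$. Let $y(T)=\|1_{(0,T)}a\|_{\mathcal X}$. This is a continuous function of $T$ with $y(0)=0$. Since $|Ja|^2\le J|a|^2$, estimate \eqref{KTest} gives $y\le C\sqrt\e+Cy^2$. Thus $y\le C\sqrt\e$. For $t\le1$ we have in addition
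\[
\|a(t)\|_{L^\infty}\le C\sqrt\e\int_0^t(t-s)^{-1/2}\big(1+s^{-1/2}\|a(s)\|_{L^\infty}\big)\,ds,
\]
which yields $\|a(t)\|_{L^\infty}\le C\sqrt\e$. This proves \eqref{a.est} on the interval of existence. By \eqref{S.eq}, $\Sigma$ is then bounded on finite time intervals, and the solution is global.

Finally, $u-a$ and $\PP\dv\Sigma$ have the same initial value, and both solve the heat equation with source $-\PP\dv\cT$. This gives \eqref{w.eq}.
\end{proof}

We measure $Z$ by
\[
h(Z)=\jb Z-\jb Z^{1/2},\qquad\tfrac12(\jb Z-1)\le h(Z)\le\jb Z-1\le\tfrac12|Z|^2 .
\]
The growth of $h$ is linear because the source in \eqref{S.eq} is controlled by the energy only in $L^1$. The term $\jb Z^{1/2}$ provides some dissipation.

\begin{lemma}\label{lem.h}
We have the pointwise inequality
\begin{equation}\label{h.ineq}
(\partial_t-\Delta)\Big(\frac\theta\tau h(Z)\Big)\le\frac{M\sqrt\theta}\tau|\cT-G|-\frac\theta\tau\Big(\frac M{2\tau}\frac{|Z|^2}{\jb Z^2}+4\big|\nabla\jb Z^{1/4}\big|^2\Big).
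\end{equation}
\end{lemma}

\begin{proof}
By \eqref{S.eq} and \eqref{ZGT},
\[
(\partial_t-\Delta)Z=-\frac M{\sqrt\theta}(\cT-G)-\frac M\tau\frac Z{\jb Z}+\frac\gamma{2\tau}Z .
\]
Write $h(Z)=f(b)$, with $b=\jb Z$ and $f(b)=b-b^{1/2}$. Then $\frac12\le f'\le1$ and $f''(b)|\nabla b|^2=4|\nabla b^{1/4}|^2$. Since $Z\mapsto\jb Z$ is convex, $(\partial_t-\Delta)b\le b^{-1}Z:(\partial_t-\Delta)Z$. Therefore
\[
(\partial_t-\Delta)h(Z)\le\frac M{\sqrt\theta}|\cT-G|-\frac M{2\tau}\frac{|Z|^2}{b^2}-4|\nabla b^{1/4}|^2+\frac\gamma{2\tau}\frac{|Z|^2}b .
\]
We have $|Z|^2/b\le2(b-1)\le4h(Z)$, so the last term is at most $h(Z)/\tau$. It is cancelled by the derivative of the prefactor, which is $(\theta/\tau)'=-(1+\gamma)\theta/\tau^2$.
\end{proof}

\subsection{Coercivity}

The next lemma says that a moderate amount of local energy is removed quickly when $M$ is large.

\begin{lemma}\label{lem.coer}
For all $A,R,\Lambda,c_0>0$ there is $M_0$ with the following property. Let $M\ge M_0$, $Z\in H^2(\R^3)$ and $W=M^{-1}\PP\dv Z$. If
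\[
\int_{\R^3}\jb x^{-4}\big(|W|^2+h(Z)\big)\le A,\qquad\int_{B_R}\big(|W|^2+h(Z)\big)\ge c_0,
\]
then
\begin{equation}\label{coer}
\int_{B_R}\Big(|\nabla W|^2+M\frac{|Z|^2}{\jb Z^2}+\big|\nabla\jb Z^{1/4}\big|^2\Big)\ge\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
Otherwise there are $M_j\to\infty$ and $Z_j,W_j$ which satisfy the hypotheses and violate \eqref{coer}. For $\varphi\in C_c^\infty(B_R)$ we have $|\nabla\PP\varphi|\le C_\varphi\jb x^{-4}$. Since $|Z_j|\le1+2h(Z_j)$,
\[
\Big|\int W_j\cdot\varphi\Big|\le\frac1{M_j}\int|Z_j||\nabla\PP\varphi|\le\frac{C_\varphi(1+A)}{M_j}\to0 .
\]
The $W_j$ are bounded in $H^1(B_R)$, so $W_j\to0$ in $L^2(B_R)$ by Rellich's theorem.

Next, $\jb{Z_j}^{1/4}$ is bounded in $H^1(B_R)\subset L^6(B_R)$. Hence $h(Z_j)$ is bounded in $L^{3/2}(B_R)$. Also $|Z_j|/\jb{Z_j}\to0$ in $L^2(B_R)$, so $h(Z_j)\to0$ in measure on $B_R$. Thus $h(Z_j)\to0$ in $L^1(B_R)$. The two limits contradict the lower bound $c_0$.
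\end{proof}

\section{A monotone quantity and global solutions}\label{sec3}

Fix a regularized flow and a point $x_0\in\R^3$. Define the density
\[
m=|w|^2+\frac\theta\tau h(Z).
\]
Let $\phi(x)=125\jb x^{-6}$, so that $\phi\ge1$ on $B_2$, and let $\zeta(s)=1-(1-s)_+^3$. To a chain $Y=(y_1,\dots,y_n)$ we attach the cut-off
\[
\chi_Y=\zeta(S),\qquad S(x,t)=\sum_{i=1}^n\phi\Big(\frac{x-y_i}{\sqrt\tau}\Big).
\]
It equals one on each ball $B_{2\sqrt\tau}(y_i)$.

We call $Y$ \emph{admissible at time $t$} if its points are at mutual distance at least $\sqrt\tau$. It is then admissible at all earlier times. Set
\begin{equation}\label{Phi}
\Phi_Y(t)=\tau^{-\gamma}\int\chi_Y\,m\,dx-\e\,\ell_{\sqrt\tau}(x_0,Y),\qquad
\Phi(t)=\sup_{Y\text{ admissible at time }t}\Phi_Y(t).
\end{equation}
The empty chain shows that $\Phi\ge0$.

\begin{proposition}\label{prop.mono}
There are $M\ge1$ and $\e_1>0$, depending only on $\beta$, such that $\Phi$ is nonincreasing whenever $\e\le\e_1$.
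\end{proposition}

The proof occupies Sections \ref{sec3.1}--\ref{sec3.3}.

\subsection{Maximizing chains}\label{sec3.1}

Fix $t>0$. Assume that a nonempty chain $Y$ with $n$ points attains the supremum in \eqref{Phi}. We write $\chi=\chi_Y$ and $\cE=\int\chi m\,dx$. Our aim is to show that, at this time and with $Y$ held fixed,
\begin{equation}\label{goal}
\cE'\le\frac\gamma\tau\,\cE .
\end{equation}

We first rescale, with $r=\sqrt{1+t}$. Divide lengths by $r$ and the variable $\tau$ by $r^2$. Multiply $u,a,w$ by $r$, multiply $G,\cT,m$ by $r^2$, and keep the values of $\Sigma,Z,\theta$. Then \eqref{w.eq}, \eqref{h.ineq} and \eqref{goal} keep their form, and the radius of the mollifier decreases. The instant under consideration becomes $\tau=1$. Since $\beta=1-4\gamma$, the functional at this instant is
\[
\Phi_Y=r^{1-2\gamma}\Big(\int\chi_Ym\,dx-\theta\,\ell(x_0,Y)\Big).
\]
We work at this instant until \eqref{goal} is proved. The points of $Y$ are now at mutual distance at least one, and
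\[
\theta\le\e,\qquad|G|\le\sqrt\theta,\qquad\alpha:=\|a\|_{L^\infty}\le C\sqrt\e .
\]

Let $D(x)=\min_i\jb{x-y_i}$, and write $D_k=D(k)$ and $\chi_k=\chi(k)$. The separation of the points gives $D^{-6}\le S\le CD^{-3}$. Since $\min(s,1)\le\zeta(s)\le3s$, the functions $\chi$ and $S$ are comparable. Hence
\begin{equation}\label{geom1}
cD^{-6}\le\chi\le CD^{-3},\qquad\chi\approx\chi_k\text{ and }D\approx D_k\text{ on }Q_k^*,\qquad\sum_k\chi_kD_k^2\le Cn .
\end{equation}
The last bound follows from $SD^2\le C\sum_i\jb{x-y_i}^{-4}$. We also have $D_l\le CD_k\jb{k-l}$.

Next, $|\nabla S|\le CS/D$ and $|\partial_tS|+|\Delta S|\le CS$. Moreover $\zeta''\le0$ and $\zeta'(S)\le3(1-\chi)^{1/2}$. Therefore
\begin{equation}\label{geom2}
|\nabla\chi|\le C\,\frac{\chi(1-\chi)^{1/2}}D,\qquad\partial_t\chi+\Delta\chi\le C\chi(1-\chi)^{1/2}.
\end{equation}

Maximality is used only through the next lemma.

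\begin{lemma}\label{lem.max}
For all $k\in\Z^3$ and $1\le i\le n$,
\begin{align}
\int_{Q_k}(1-\chi)\,m&\le C\theta D_k^\beta,\label{insert}\\
\int\phi(x-y_i)\,m&\ge\theta/3 .\label{remove}
\end{align}
\end{lemma}

\begin{proof}
For \eqref{insert} we may assume that $\chi(y)<1$ at some $y\in Q_k$. Then $y$ is at distance more than $2$ from $Y$. Insert $y$ into the chain just after the nearest point $y_i$. The new chain is admissible, and its cost exceeds that of $Y$ by at most $1+2|y-y_i|^\beta\le CD_k^\beta$. Its cut-off is at least $\chi$ everywhere, and it equals one on $B_2(y)\supset Q_k$. Since $Y$ is maximizing, \eqref{insert} follows.

Deleting $y_i$ lowers the cost by at least one. It lowers the cut-off by at most $3\phi(x-y_i)$. This gives \eqref{remove}.
\end{proof}

Combining \eqref{insert} with \eqref{geom1} and \eqref{geom2}, we obtain
\begin{equation}\label{layer}
\int\chi(1-\chi)m\le C\theta n,\qquad
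\big\||w||\nabla\chi|\big\|_{L^2(Q_k)}\le C\sqrt\theta\,\chi_k,\qquad
\int_{Q_k}(1-\chi)|w|\le C\sqrt\theta\,D_k^{\beta/2}.
\end{equation}

\subsection{The flux estimate}

Define the dissipation density
\[
g=|\nabla w|^2+\theta\Big(M\frac{|Z|^2}{\jb Z^2}+\big|\nabla\jb Z^{1/4}\big|^2\Big).
\]

\begin{lemma}\label{lem.flux}
There are $c_1,C_1>0$, depending only on $\beta$, such that if $M\sqrt\e\le c_1$, then
\begin{equation}\label{flux}
\cE'+\frac12\int\chi g\le\frac\gamma2\,\cE+C_1\theta n .
\end{equation}
\end{lemma}

\begin{proof}
Let $\cD=\int\chi|\nabla w|^2$. Decompose
\[
\cT=Jw\otimes w+\cL,\qquad\cL=Ja\otimes w+Jw\otimes a+G,\qquad|\cL|\le\alpha(|w|+|Jw|)+\sqrt\theta .
\]
Multiply the second equation in \eqref{w.eq} by $2\chi w$, multiply \eqref{h.ineq} by $\chi$, and integrate. Since $w$ and $Jw$ are divergence free, we get
\[
\cE'+\frac32\cD+\frac12\int\chi g\le I_1+I_2+I_3+I_4+I_5,
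\]
where
\begin{gather*}
I_1=\int(\partial_t\chi+\Delta\chi)m,\qquad I_2=M\sqrt\theta\int\chi|\cT-G|,\qquad I_3=2\int\chi\,\cL:\nabla w,\\
I_4=\int\big(|w||Jw|+2|\cL|+2|\Pi_0\cT|\big)|w||\nabla\chi|,\qquad I_5=2\int(\Pi_1\cT)\,w\cdot\nabla\chi .
\end{gather*}

\emph{The local terms.} By \eqref{geom1} we have $\int\chi\le Cn$ and $\int\chi|Jw|^2\le C\cE$. Using also \eqref{geom2}, \eqref{layer} and the Cauchy-Schwarz inequality, we find
\[
I_1\le C\sqrt{\theta n\cE},\qquad I_2\le CM\sqrt\e\,\big(\cE+\sqrt{\theta n\cE}\big),\qquad I_3\le\cD+C\e\cE+C\theta n .
\]
For $I_4$ we use the second bound in \eqref{layer}, the $L^2$ bound for $\Pi_0$, and the embedding $H^1\subset L^4$. This gives
\begin{align*}
I_4&\le C\sqrt\theta\sum_k\chi_k\Big(\|w\|_{H^1(Q_k^*)}^2+\alpha\|w\|_{L^2(Q_k^*)}+\sqrt\theta\Big)\\
&\le C\sqrt\e\,(\cE+\cD)+C\sqrt{\theta n\cE}+C\theta n .
\end{align*}

\emph{The far field pressure.} Since $w\in L^2$ is divergence free and $K\in H^1$, we have $\int(w\cdot\nabla)K(x-y)\,dx=0$ for every $y$. So, for any bounded function $\omega$,
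\begin{equation}\label{comm}
|I_5|\le C\iint\jb{x-y}^{-4}\,|\chi(x)-\omega(y)|\,|w(x)|\,|\cT(y)|\,dx\,dy .
\end{equation}
By \eqref{geom1} there is a constant $L_0$ such that $\chi\le\frac12$ on $Q_l^*$ whenever $D_l>L_0$. Call the cube $Q_l$ \emph{outer} in this case, and \emph{inner} otherwise. We take $\omega=1$ on the inner cubes and $\omega=0$ on the outer cubes. For every $l$,
\begin{equation}\label{TL1}
\int_{Q_l}|\cT|\le C\big(\|w\|_{L^2(Q_l^*)}^2+\alpha\|w\|_{L^2(Q_l^*)}+\sqrt\theta\big).
\end{equation}

There are at most $Cn$ inner cubes, and $\chi_l\ge c$ on them. For an inner cube, the third bound in \eqref{layer} gives
\[
\sum_k\jb{k-l}^{-4}\int_{Q_k}(1-\chi)|w|\le C\sqrt\theta\sum_k\jb{k-l}^{-4+\beta/2}\le C\sqrt\theta .
\]
By \eqref{TL1}, the inner cubes contribute to \eqref{comm} at most $C\sqrt\e\,\cE+C\sqrt{\theta n\cE}+C\theta n$.

For an outer cube, \eqref{insert} gives $\|w\|_{L^2(Q_l^*)}^2\le C\theta D_l^\beta$. Hence $\int_{Q_l}|\cT|\le C\sqrt\theta D_l^\beta$. Since $\beta<1$, the outer cubes contribute at most
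\[
C\sqrt\theta\sum_{k,l}\jb{k-l}^{-4}\chi_k\|w\|_{L^2(Q_k)}D_l^\beta\le C\sqrt\theta\sum_k\chi_kD_k^\beta\|w\|_{L^2(Q_k)}\le C\sqrt{\theta n\cE}.
\]
In the last step we used \eqref{geom1}.

\emph{Conclusion.} For $M\sqrt\e\le1$, the five bounds add up to
\[
\cE'+\frac12\cD+\frac12\int\chi g\le CM\sqrt\e\,(\cE+\cD)+C\sqrt{\theta n\cE}+C\theta n .
\]
Choose $c_1\le1$ with $Cc_1\le\gamma/4$, and apply Young's inequality to the middle term on the right.
\end{proof}

\subsection{Monotonicity}\label{sec3.3}

\begin{lemma}\label{lem.gain}
If $M$ is large enough, depending only on $\beta$, then
\[
\frac\gamma2\,\cE\le C_1\theta n\qquad\text{implies}\qquad\frac12\int\chi g\ge C_1\theta n .
\]
\end{lemma}

\begin{proof}
Let $\mu_i=\int\jb{x-y_i}^{-4}m$. On $\{\chi\ge\frac12\}$ we use the bound $\sum_i\jb{x-y_i}^{-4}\le C$. On $\{\chi<\frac12\}$ we use \eqref{insert} and $D_k\le\jb{k-y_i}$. This gives
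\[
\sum_i\mu_i\le C\cE+C\theta\sum_i\sum_k\jb{k-y_i}^{-4+\beta}\le C\theta n .
\]
So there is $A=A(\beta)$ such that $\mu_i\le A\theta$ for at least $n/2$ indices $i$.

Let $R^2=750A$. For each of these indices, \eqref{remove} gives
\[
\frac\theta3\le125\int_{B_R(y_i)}m+\frac{125}{R^2}A\theta,\qquad\text{and hence}\qquad\int_{B_R(y_i)}m\ge\frac\theta{750}.
\]
By \eqref{w.eq} and \eqref{ZGT}, $\theta^{-1/2}w=M^{-1}\PP\dv Z$. We can therefore apply Lemma \ref{lem.coer} centered at $y_i$. It shows that $\int_{B_R(y_i)}g\ge\Lambda\theta$, provided $M\ge M_0(A,R,\Lambda,1/750)$.

Finally, $\sum_i1_{B_R(y_i)}\le C_R\chi$, because $\chi$ is comparable to $S$. Thus $\int\chi g\ge\Lambda\theta n/(2C_R)$. We take $\Lambda=4C_1C_R$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.mono}]
Fix $M$ by Lemma \ref{lem.gain}. Then fix $\e_1$ so that Lemmas \ref{lem.split} and \ref{lem.flux} apply for $\e\le\e_1$. If $\frac\gamma2\cE\ge C_1\theta n$, then \eqref{goal} follows from \eqref{flux}. Otherwise it follows from \eqref{flux} and Lemma \ref{lem.gain}.

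We return to the original variables. The cost $\ell_{\sqrt\tau}(x_0,Y)$ of a nonempty chain has a positive time derivative. So \eqref{goal} shows that
\begin{equation}\label{strict}
\Phi_Y'(t)<0\quad\text{whenever }t>0\text{ and }Y\text{ is a nonempty maximizer at time }t.
\end{equation}

Let $0\le t_1<t_2$. Consider all pairs $(t,Y)$ with $t\in[t_1,t_2]$ and $Y$ admissible at time $t$. The norm $\|m(t)\|_{L^1}$ is bounded on $[t_1,t_2]$. Hence the condition $\Phi_Y(t)\ge0$ bounds the cost of $Y$, and so it bounds both the number and the positions of its points. Admissibility is a closed condition. Therefore $\Phi_Y(t)$ attains its maximum at some pair $(t,Y)$.

If $Y$ is empty, the maximum is $0\le\Phi(t_1)$. If $Y$ is nonempty, it is admissible at all earlier times, and \eqref{strict} forces $t=t_1$. In both cases $\Phi(t_2)\le\Phi(t_1)$.
\end{proof}

\subsection{Global solutions}\label{sec3.4}

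\begin{proof}[Proof of Theorem \ref{th.det}]
Take $M$ from Proposition \ref{prop.mono}. The number $\e\le\e_1$ is fixed in Step 4, and then $\kappa$ is given by Step 1. Let $\vartheta\in C_c^\infty$ satisfy $0\le\vartheta\le1$ and $|\nabla\vartheta|\le1$. Consider the regularized flow $u$ with mollifier $J_\lambda$ and potential $J_\lambda(\vartheta\psi)$. The bounds below do not depend on $\vartheta$ or $\lambda$.

\medskip\noindent\emph{Step 1: The initial value of $\Phi$.} Since $h(Z)\le\frac12|Z|^2$, we have
\[
\int_{Q_k}m(0)\le CM^2\sum_{|l|\le2}e_{k+l}.
\]
Let $Y$ be nonempty and admissible at time zero. Let $Y'$ list the lattice points $k$ for which $Q_k$ meets $Y$, in the order of first visit. Each cube contains a bounded number of points of $Y$. For $l\in\Z^3$, the translated chain satisfies $\ell(x_0,Y'+l)\le C\ell(x_0,Y)+|l|^\beta$. Using $\chi_Y\le3S$, \eqref{Ndef} and $\ell(x_0,Y)\ge1$, we get
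\[
\int\chi_Ym(0)\le CM^2\sum_l\jb l^{-6}\sum_{k\in Y'+l}e_k\le C_2M^2\big(N(x_0)+\kappa\,\ell(x_0,Y)\big).
\]
We set $\kappa=\e/(C_2M^2)$. Then Proposition \ref{prop.mono} gives
\begin{equation}\label{Phibound}
\Phi(t)\le\Phi(0)\le C_2M^2N(x_0)\qquad\text{for all }t\ge0,\ x_0\in\R^3 .
\end{equation}

\medskip\noindent\emph{Step 2: Uniform bounds.} Take $x_0=x$ and put $C_3=2C_2M^2$. Apply \eqref{Phibound} to the chain with one point $y$. Since $\gamma+\beta/2\le1/2$, this and \eqref{a.est} give
\begin{equation}\label{U1}
\int_{B_{\sqrt\tau}(y)}|u(t)|^2\le C\e\sqrt\tau\,\Big\langle\frac{y-x}{\sqrt\tau}\Big\rangle^\beta+C_3\tau^\gamma N(x).
\end{equation}

Now let $R\ge\sqrt\tau$. Take for $Y$ the points of $x+\sqrt\tau\,\Z^3$ in the cube of side $4R$ centered at $x$, ordered so that consecutive points are neighbors. Then $\chi_Y=1$ on $B_R(x)$, and $\ell_{\sqrt\tau}(x,Y)\le C\tau^{\beta/2}(R/\sqrt\tau)^3$. By \eqref{Phibound},
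\[
\int_{B_R(x)}|w(t)|^2\le C\e R^3\tau^{-1-\gamma}+C_3\tau^\gamma N(x).
\]
Together with \eqref{a.est}, this proves \eqref{det1} for the regularized flow. Using it with radius $2R$ and integrating over $0<t<R^2$, we obtain \eqref{det2} as well.

\medskip\noindent\emph{Step 3: Passage to the limit.} Let $u^j$ correspond to $\lambda=1/j$ and to a cut-off $\vartheta$ which equals one on $B_{3j}$. Then $u^j(0)\to u_0$ in $L^2_\loc$. By \eqref{U1},
\begin{equation}\label{U2}
\int_{Q_k}|u^j(t)|^2\le C(T,N(0))\jb k^\beta\qquad\text{for }0\le t\le T.
\end{equation}
Lemma \ref{lem.diss} bounds $\nabla u^j$, $u^j$ and $\tilde\pi^j$ in $L^2$, $L^{10/3}$ and $L^{5/3}$, respectively, on every set $B_R\times(0,T)$. The equation then bounds $\partial_tu^j$ in $L^{3/2}(0,T;W^{-1,3/2}(B_R))$. By the Aubin-Lions and Arzel\`a-Ascoli theorems, a subsequence converges to some $u$ in
\[
\mathcal Z=L^3_\loc(\R^3\times[0,\infty))\cap C([0,\infty);H^{-1}_\loc).
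\]
By \eqref{K} and \eqref{U2}, the tails of the far field pressure are uniformly small. Hence $\tilde\pi^j$ converges in $L^{3/2}_\loc(\R^3\times[0,\infty))$ to
\[
\pi=\Pi_0(u\otimes u)+\int\big(K(x-y)-K(-y)\big):u\otimes u(y)\,dy .
\]
This is the required pressure expansion.

We can now pass to the limit in \eqref{reg} and, by lower semicontinuity, in \eqref{LEE}. We obtain the local energy inequality, including its form integrated from $t=0$ with data $u_0$. That inequality and weak continuity give $u(t)\to u_0$ in $L^2_\loc$. So $u$ is a global local energy solution. The bounds \eqref{det1} and \eqref{det2} pass to the limit.

\medskip\noindent\emph{Step 4: Eventual regularity.} We use the criterion of Caffarelli, Kohn and Nirenberg \cite{CKN}, in the form given by Lin \cite{Lin}. There are absolute constants $\e_*,C_*>0$ such that a suitable weak solution with
\[
\int_{-1}^0\int_{B_1}\big(|u|^3+|\pi|^{3/2}\big)\le\e_*
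\]
satisfies $|u|\le C_*$ a.e.\ in $B_{1/2}\times(-\frac14,0)$.

Let $t\ge1+(C_3N(x)/\e)^{4/(1+\beta)}$ and $r=\sqrt t$. Then $C_3N(x)r^{2\gamma-1}\le\e$. The fields $v^j(y,s)=ru^j(x+ry,r^2s)$ are regularized flows, and \eqref{U1} gives
\[
\int_{Q_k}|v^j(s)|^2\le C\e\jb k^\beta\qquad\text{for }\tfrac18\le s\le\tfrac98 .
\]
Here $C$ is independent of $M$ and $\e$. Apply Lemma \ref{lem.diss} and let $j\to\infty$. After a function of time is subtracted from the pressure, the rescaled limit satisfies
\[
\int_{1/8}^{9/8}\!\int_{B_1}\big(|v|^3+|\pi_v|^{3/2}\big)\le C\e^{3/2}.
\]
We fix $\e\le\e_1$ so that $C\e^{3/2}\le\e_*$. The criterion then gives \eqref{eventual}. All parameters now depend only on $\beta$, and the theorem is proved.
\end{proof}

\section{Random data}\label{sec4}

It remains to show that $N(0)$ is almost surely finite. We drop the base point from the notation. The definition \eqref{Ndef} shows that $N_\kappa(X)$ is nondecreasing in $X$ and nonincreasing in $\kappa$. It also gives, for $s_j\ge0$,
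\begin{equation}\label{subadd}
N_\kappa\Big(\sum_js_jX^j\Big)\le\sum_js_jN_{\kappa_j}(X^j)\qquad\text{if }\sum_js_j\kappa_j\le\kappa .
\end{equation}
Deleting points from a chain does not increase its cost. So in \eqref{Ndef} it suffices to use chains on which $X$ is positive.

\subsection{A Peierls estimate}

\begin{lemma}\label{lem.peierls}
Let $p>3/\beta$ and $R\in\mathbb N$. Let $X_k\ge0$ be random variables with $\Ex X_k^p\le\delta$. Assume that they are independent within each residue class of $\Z^3$ modulo $R\Z^3$. There are $c,C>0$, depending only on $p$ and $\beta$, such that if $\delta R^{9/\beta}\le c$, then
\[
N_2(X)<\infty\ \text{ almost surely},\qquad\Prob\big(N_2(X)>0\big)\le C\delta R^{3+9/\beta}.
\]
\end{lemma}

\begin{proof}
For $j\ge1$ and a residue class $\mathcal C$, let $\xi_k^{j,\mathcal C}=1$ if $k\in\mathcal C$ and $X_k>2^{j-1}$, and let it be $0$ otherwise. Then $X\le1+\sum_{j,\mathcal C}2^j\xi^{j,\mathcal C}$. The constant sequence $1$ has $N_1(1)=0$. Put $\kappa_j=(2^{j+1}j^2R^3)^{-1}$. Since $\sum_{j,\mathcal C}2^j\kappa_j\le1$, inequality \eqref{subadd} gives
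\begin{equation}\label{Nsum}
N_2(X)\le\sum_{j,\mathcal C}2^jN_{j,\mathcal C},\qquad N_{j,\mathcal C}=N_{\kappa_j}(\xi^{j,\mathcal C}).
\end{equation}

Fix $j$ and $\mathcal C$. Summing over all nonempty chains $(k_1,\dots,k_n)$ in $\mathcal C$, with $k_0$ the base point, define
\[
\Xi=\sum_{n\ge1}\ \sum_{k_1,\dots,k_n}\ \prod_{i=1}^n\xi_{k_i}^{j,\mathcal C}\exp\big(1-\kappa_j|k_i-k_{i-1}|^\beta\big).
\]
If $N_{j,\mathcal C}>0$, then $\Xi\ge\exp(N_{j,\mathcal C})>1$.

The points of a chain are distinct, so the factors are independent. Also $\sum_k\exp(-\kappa_j|k-y|^\beta)\le C\kappa_j^{-3/\beta}$ for every $y$. By Chebyshev's inequality,
\[
\Ex\,\Xi\le\sum_{n\ge1}q_j^n,\qquad q_j=C\delta\,2^{-jp}\kappa_j^{-3/\beta}\le C\delta R^{9/\beta}j^{6/\beta}2^{-j(p-3/\beta)} .
\]
If $c$ is small, then $q_j\le\frac12$ for all $j$. Hence each $N_{j,\mathcal C}$ is almost surely finite, and
\[
\sum_{j,\mathcal C}\Prob(N_{j,\mathcal C}>0)\le2R^3\sum_jq_j\le C\delta R^{3+9/\beta}.
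\]
By the Borel-Cantelli lemma, only finitely many terms in \eqref{Nsum} are nonzero.
\end{proof}

\subsection{Almost sure relaxation}

\begin{proof}[Proof of Theorem \ref{th.random}]
By Theorem \ref{th.det}, it suffices to prove that $N_\kappa(e)<\infty$ almost surely, for a suitable $\beta$ and the corresponding $\kappa$.

In case (II), fix $\beta\in(3/p,1)$. Apply Lemma \ref{lem.peierls} to $X_k=2e_k/\kappa$, with $R=\lceil L\rceil+1$. Its hypothesis holds if $\delta(p,L)$ is small, and $N_\kappa(e)=\frac\kappa2N_2(X)$.

In case (I), take $\beta=\frac12$ and put $\psi_l=\curl(-\Delta)^{-1}F_l$. The Calder\'on-Zygmund inequality and the bound $|\nabla\Gamma(x)|\le C|x|^{-2}$ give
\[
\|\psi_l\|_{H^1(Q_k)}\le C\jb{k-l}^{-2}\|F_l\|_{L^2}.
\]
In particular, $\psi_l\in H^1(\R^3)$. Let $\psi'\in H^1(\R^3)$ be the sum of the $\psi_l$ over the finitely many exceptional indices. For $j\ge0$, let $V_k^j$ be the sum of the $\psi_l$ over the other indices with $2^j\le1+|l-k|<2^{j+1}$.

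The summands of $V_k^j$ are independent and centered. The Marcinkiewicz-Zygmund inequality in the Hilbert space $H^1(Q_k)$ therefore yields
\begin{equation}\label{MZ}
\big(\Ex\|V_k^j\|_{H^1(Q_k)}^{100}\big)^{1/100}\le C\delta_0^{1/100}\Big(\sum_{1+|l-k|\ge2^j}\jb{k-l}^{-4}\Big)^{1/2}\le C\delta_0^{1/100}2^{-j/2}.
\end{equation}
The same inequality shows that the series defining $\psi$ converges in $H^1_\loc$, in the mean.

By the Cauchy-Schwarz inequality,
\[
e_k\le2\|\psi'\|_{H^1(Q_k)}^2+C\sum_{j\ge0}2^{j/4}\|V_k^j\|_{H^1(Q_k)}^2=2\|\psi'\|_{H^1(Q_k)}^2+\sum_{j\ge0}s_jX_k^j .
\]
Here $s_j=c\kappa2^{-j/4}$, with $c$ chosen so that $\sum_j2s_j\le\kappa$, and $X_k^j=C'\kappa^{-1}2^{j/2}\|V_k^j\|_{H^1(Q_k)}^2$. By \eqref{subadd},
\begin{equation}\label{NI}
N_\kappa(e)\le2\|\psi'\|_{H^1(\R^3)}^2+\sum_js_jN_2(X^j).
\end{equation}

For fixed $j$, the $X_k^j$ are independent within each residue class modulo $2^{j+2}\Z^3$. By \eqref{MZ}, $\Ex(X_k^j)^{50}\le C\delta_02^{-25j}$. Since $9/\beta=18$, Lemma \ref{lem.peierls} applies for every $j$ if $\delta_0$ is small. It shows that $N_2(X^j)$ is almost surely finite, and that
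\[
\Prob\big(N_2(X^j)>0\big)\le C\delta_02^{-25j+21j}.
\]
By the Borel-Cantelli lemma, the sum in \eqref{NI} has almost surely only finitely many nonzero terms.
\end{proof}

\subsection{Homogeneous statistical solutions}

\begin{proof}[Proof of Theorem \ref{th.hom}]
We average the approximations over translations, in the spirit of \cite{VF}. Let $u^j$ be the regularized flows of Step 3 in Section \ref{sec3.4}. They depend continuously on $\psi\in H^1_\loc$. Let $z_j$ be uniformly distributed in $B_j$ and independent of $\psi$, and put $v^j=u^j(\cdot+z_j,\cdot)$.

Let $N_j$ be the number $N(0)$ computed from $\psi(\cdot+z_j)$. By translation invariance, $N_j$ has the law of $N(0)$, which is almost surely finite. The flow $v^j$ is obtained by cutting off and mollifying $\psi(\cdot+z_j)$. So it satisfies \eqref{det1}, \eqref{det2} and \eqref{U1} with $N(x)$ replaced by $N_j+\kappa|x|^\beta$. On $B_j$, the field $v^j(0)$ has the law of $J_{1/j}\curl\psi$.

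By the compactness shown in Step 3, the laws of $(v^j,v^j(0),N_j)$ are tight in $\mathcal Z\times L^2_\loc\times\R$. By the theorems of Prokhorov and Skorokhod, we may assume that a subsequence converges almost surely to some $(u,u_0,N)$. The field $u_0$ has the law of $\curl\psi$.

Steps 3 and 4 use only the regularized equation, the three bounds just listed, and the convergence of the data in $L^2_\loc$. So they apply to almost every sample. Hence $u$ is almost surely a global local energy solution with data $u_0$, and it relaxes. For fixed $z$, the total variation distance between the laws of $z_j$ and $z_j+z$ tends to zero. Therefore the law of $u$ is translation invariant.

To prove \eqref{meandecay}, fix $t$ and let $\rho(x)=\int_{x+Q_0}|u(t)|^2$. For $\Lambda>0$, translation invariance and Jensen's inequality give
\[
\Ex\min(\rho(0),\Lambda)=\Ex\frac1{|B_R|}\int_{B_R}\min(\rho,\Lambda)\le\Ex\min\Big(\frac1{|B_R|}\int_{B_{R+2}}|u(t)|^2,\ \Lambda\Big).
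\]
Let $R\to\infty$, using \eqref{relax} and the reverse Fatou lemma, and then let $\Lambda\to\infty$. This is the first bound in \eqref{meandecay}. For the second, apply the same argument to $\rho(x)=\int_0^T\int_{x+Q_0}|u|^2$, use the second bound in \eqref{relax}, and let $T\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AOT} A. Azouani, E. Olson and E. S. Titi, Continuous data assimilation using general interpolant observables, J. Nonlinear Sci. 24 (2014), 277--304.

\bibitem{Bas} A. Basson, Homogeneous statistical solutions and local energy inequality for 3D Navier-Stokes equations, Comm. Math. Phys. 266 (2006), 17--35.

\bibitem{Bat} G. K. Batchelor, \emph{The Theory of Homogeneous Turbulence}, Cambridge University Press, 1953.

\bibitem{BG} L. Boccardo and T. Gallou\"et, Non-linear elliptic and parabolic equations involving measure data, J. Funct. Anal. 87 (1989), 149--169.

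\bibitem{BCT} Z. Bradshaw, M. Chernobai and T.-P. Tsai, Global Navier-Stokes flows in intermediate spaces, arXiv:2310.15142.

\bibitem{BKT} Z. Bradshaw, I. Kukavica and T.-P. Tsai, Existence of global weak solutions to the Navier-Stokes equations in weighted spaces, Indiana Univ. Math. J. 71 (2022), 191--212.

\bibitem{BLT} Z. Bradshaw, C.-C. Lai and T.-P. Tsai, Mild solutions and spacetime integral bounds for Stokes and Navier-Stokes flows in Wiener amalgam spaces, arXiv:2207.04298.

\bibitem{BT20} Z. Bradshaw and T.-P. Tsai, Global existence, regularity, and uniqueness of infinite energy solutions to the Navier-Stokes equations, Comm. Partial Differential Equations 45 (2020), 1168--1201.

\bibitem{BT21} Z. Bradshaw and T.-P. Tsai, Local energy solutions to the Navier-Stokes equations in Wiener amalgam spaces, SIAM J. Math. Anal. 53 (2021), 1993--2026.

\bibitem{CKN} L. Caffarelli, R. Kohn and L. Nirenberg, Partial regularity of suitable weak solutions of the Navier-Stokes equations, Comm. Pure Appl. Math. 35 (1982), 771--831.

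\bibitem{Cal} C. P. Calder\'on, Existence of weak solutions for the Navier-Stokes equations with initial data in $L^p$, Trans. Amer. Math. Soc. 318 (1990), 179--200.

\bibitem{CH} A. Cheskidov and H. Hou, Global existence of smooth solutions to the Navier-Stokes equations for initial data with infinite energy, arXiv:2610.18797.

\bibitem{CGGK} J. T. Cox, A. Gandolfi, P. S. Griffin and H. Kesten, Greedy lattice animals I: upper bounds, Ann. Appl. Probab. 3 (1993), 1151--1169.

\bibitem{FL} P. G. Fern\'andez-Dalgo and P. G. Lemari\'e-Rieusset, Weak solutions for Navier-Stokes equations with initial data in weighted $L^2$ spaces, Arch. Ration. Mech. Anal. 237 (2020), 347--382.

\bibitem{Kato} T. Kato, Strong $L^p$-solutions of the Navier-Stokes equation in $\R^m$, with applications to weak solutions, Math. Z. 187 (1984), 471--480.

\bibitem{KS} N. Kikuchi and G. Seregin, Weak solutions to the Cauchy problem for the Navier-Stokes equations satisfying the local energy inequality, Amer. Math. Soc. Transl. Ser. 2, 220 (2007), 141--164.

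\bibitem{KT} H. Koch and D. Tataru, Well-posedness for the Navier-Stokes equations, Adv. Math. 157 (2001), 22--35.

\bibitem{KwT} H. Kwon and T.-P. Tsai, Global Navier-Stokes flows for non-decaying initial data with slowly decaying oscillation, Comm. Math. Phys. 375 (2020), 1665--1715.

\bibitem{LR} P. G. Lemari\'e-Rieusset, \emph{Recent Developments in the Navier-Stokes Problem}, Chapman \& Hall/CRC, 2002.

\bibitem{Leray} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, Acta Math. 63 (1934), 193--248.

\bibitem{Lin} F. Lin, A new proof of the Caffarelli-Kohn-Nirenberg theorem, Comm. Pure Appl. Math. 51 (1998), 241--257.

\bibitem{MT} Y. Maekawa and Y. Terasawa, The Navier-Stokes equations with initial data in uniformly local $L^p$ spaces, Differential Integral Equations 19 (2006), 369--400.

\bibitem{NPS} A. R. Nahmod, N. Pavlovi\'c and G. Staffilani, Almost sure existence of global weak solutions for supercritical Navier-Stokes equations, SIAM J. Math. Anal. 45 (2013), 3431--3452.

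\bibitem{Saf} P. G. Saffman, The large-scale structure of homogeneous turbulence, J. Fluid Mech. 27 (1967), 581--593.

\bibitem{Sch} M. E. Schonbek, $L^2$ decay for weak solutions of the Navier-Stokes equations, Arch. Rational Mech. Anal. 88 (1985), 209--222.

\bibitem{VF} M. J. Vishik and A. V. Fursikov, \emph{Mathematical Problems of Statistical Hydromechanics}, Kluwer, 1988.

\end{thebibliography}
\end{document}
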